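\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}
\def\HH{{\mathbb H}}
\def\PP{{\mathbb P}}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\ep}{\varepsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\BOX}{\rule{2mm}{2mm}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{definition}[lemma]{DEFINITION}
\numberwithin{equation}{section}

\begin{document}

\title{Meromorphic functions sharing four values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nevanlinna determined the pairs of meromorphic functions on $\CC$ that
share four values with multiplicities. We determine the pairs that share
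four values when multiplicities are ignored. Up to M\"obius transformations
and composition with entire functions, they are the four known pairs of
Nevanlinna, Gundersen, Reinders and Steinmetz. As a consequence, if one of
the four values is shared with multiplicities, then all four are. This
answers a question of Gundersen.
\end{abstract}

\maketitle

\section{Introduction and the statement of the main result}

The subject of this paper is the four-value problem of Nevanlinna theory.
In 1926 Nevanlinna \cite{Ne} proved that a meromorphic function on $\CC$ is
determined by the preimages of five values. He also found all pairs of
functions that take four values at the same points with the same
multiplicities. Gundersen \cite{G1} discovered in 1979 that there are further
pairs when multiplicities are ignored, and two more were found by Steinmetz
\cite{St1} and Reinders \cite{Re}. Whether there are others has remained
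open; see the survey \cite{St2}. We show that there are none.

\begin{definition}
Two nonconstant meromorphic functions $f,g$ {\bf\em share} the value
$a\in\PP^1$ if $f^{-1}(a)=g^{-1}(a)$ as sets. A point of this set has
{\bf\em type} $(p,q)$ if $f$ and $g$ have multiplicities $p$ and $q$ there.
The value is shared {\bf\em with multiplicities} if $p=q$ at all such points.
\end{definition}

Each of the four known examples consists of a Riemann surface $X$, which is
$\CC^*$ or an elliptic curve, and two functions $x,y$ on $X$. We name them by
the initials of their discoverers.

\begin{itemize}
\item[(N)] $X=\CC^*$, $x=t$ and $y=1/t$. The values are $0,\infty,1,-1$.
\item[(G)] $X=\CC^*$, the values are $0,\infty,1,-1/8$, and
$$x=\frac{t+1}{(t-1)^2},\qquad y=\frac{(t+1)^2}{8(t-1)}.$$
\item[(R)] $X$ is the elliptic curve $v^2=u(u+1)(u+4)$, the values are
$0,\infty,1,-1$, and
$$x=\frac{uv}{4(u+1)},\qquad y=\frac{(u+4)v}{4(u+1)^2}.$$
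\item[(S)] $X$ is the elliptic curve $uv(u+v)=2$, the values are $\infty$ and
the cube roots of unity, and
$$x=\frac{4-u^3}{3u^2},\qquad y=\frac{4-v^3}{3v^2}.$$
\end{itemize}

\begin{theorem}\label{main}
Two distinct nonconstant meromorphic functions $f,g$ on $\CC$ share four
values if and only if, after applying one M\"obius transformation to both and
possibly interchanging them,
$$f=x\circ h,\qquad g=y\circ h,$$
where $(X,x,y)$ is one of {\rm (N), (G), (R), (S)} and $h:\CC\ra X$ is
holomorphic and nonconstant.
\end{theorem}

In particular $f$ and $g$ are algebraically dependent, and only three
quadruples of values can occur, up to M\"obius transformations.

\begin{cor}\label{cm}
If two nonconstant meromorphic functions on $\CC$ share four values, one of
them with multiplicities, then they share all four with multiplicities.
\end{cor}

The corollary answers Gundersen's ``3IM+1CM'' question \cite{G3}. Its
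conclusion was proved by Gundersen when three values \cite{G1}, and then two
values \cite{G2}, are shared with multiplicities. For one value it was known
under extra hypotheses on the cross ratio or on the frequency of the shared
points \cite{Mu,G3}, and the preprint \cite{LZY} treats functions of finite
order. As far as we know, the algebraic dependence in theorem~\ref{main} was
known only under additional assumptions, such as the conditions on the types
in \cite{Re}. We make no assumption on growth or on types.

One step of the proof resembles an argument of Lu and Winkelmann \cite{LW}. They use a
second main theorem truncated at level one \cite{NWY} to show that an entire
curve meets a certain divisor in many distinct points. The geometry forces
these intersections to be multiple, and this violates the First Main Theorem
unless the curve is algebraically degenerate. We consider the curve
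$F=(f,g)$ in $\PP^1\times\PP^1$. The second main theorem at level one supplies
the shared points. What is missing is a divisor with which $F$ must have
multiple contact there, since we have no Albanese map to provide one.

We find the divisor by hyperbolic geometry. On the set where $f\ne g$, both
functions turn out to be asymptotically isometries onto the four-punctured
sphere. So $F$ is asymptotic to correspondences of that surface without fixed
points. These are classified in section~3, and they are the required divisors.

Several tools are borrowed. The comparison of Poincar\'e metrics and the
length--area argument go back to Ahlfors \cite{Ah}. Limit currents of entire
curves are due to McQuillan \cite{McQ}, and $\lambda$-lengths to Penner
\cite{Pe}. The auxiliary functions at the very end are those of Mues
\cite{Mu}. Besides standard Nevanlinna theory \cite{Ha} and a case of Ratner's
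theorem, we use the following two results.

\begin{theorem}[\cite{Ne}, \cite{G2}]\label{known}
Let $f\neq g$ be nonconstant meromorphic functions on $\CC$ sharing four
values. If all four are shared with multiplicities, then after a M\"obius
transformation the values are $0,\infty,1,-1$ and $fg=1$. If two of them are
shared with multiplicities, then all four are.
\end{theorem}

\section{Preliminaries on the four-punctured sphere}

Fix distinct points $a_1,\dots,a_4\in\PP^1$ and let $Y$ be their complement.
Let $\pi:\HH\ra Y$ be the universal covering, with group
$\Gamma\subset{\rm PSL}_2(\RR)$. Hyperbolic metrics have curvature $-1$, so
the area form $\omega_Y$ has mass $4\pi$. We represent M\"obius
transformations of $\HH$ by matrices of determinant one.

For $u\in\RR^2\setminus\{0\}$ put $T_u(w)=w+\det(u,w)\,u$. For every matrix
$M$ and integer $k$,
\begin{equation}\label{trace}
\tr(T_u^kM)=\tr M+k\det(u,Mu).
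\end{equation}
We call $u$, taken up to sign, a {\em cusp vector} if $T_u$ generates a
maximal parabolic subgroup of $\Gamma$. It has {\em colour} $i$ if its fixed
point lies over $a_i$. The group $\Gamma$ is transitive on the cusp vectors of
each colour. The number $|\det(u,u')|$ is the $\lambda$-length \cite{Pe} of
the geodesic joining two cusps, measured from the horocycles of length one.

The vector $(1,0)$ is a cusp vector when the stabilizer of $\infty$ is
generated by $\tau\mapsto\tau+1$. We then write the other cusp vectors as
$u=\ell(u)\,(\xi(u),1)$ with $\ell(u)>0$. Thus
\begin{equation}\label{gap}
|\det(u,u')|=\ell(u)\ell(u')\,|\xi(u)-\xi(u')|.
\end{equation}

\begin{lemma}\label{tri}
There are numbers $0<\alpha\le\beta\le\ka\le1/2$ with $\alpha+\beta+\ka=1$
that determine $Y$ up to isometry and have the following property. For each
$i$ there is a coordinate $\tau$ on $\HH$, possibly of reversed orientation,
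in which $(1,0)$ is a cusp vector of colour $i$ and there are cusp vectors
with the following data:
$$
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|ccccc}
 & u_1&u_2&u_3&u_2'&u_3'\\ \hline
\xi& 0&\ka&-\beta&-\frac{\beta\ka}{1-\beta}&\frac{\beta\ka}{1-\ka}\\
\ell&(\beta\ka)^{-1/2}&(\alpha\ka)^{-1/2}&(\alpha\beta)^{-1/2}&
\frac{1-\beta}{\beta}\,\ell(u_2)&\frac{1-\ka}{\ka}\,\ell(u_3)
\end{array}
$$
The vector $u_j'$ has the colour of $u_j$.
\end{lemma}

\noindent
{\bf Proof:} Write $\PP^1=(\CC/\Lambda)/\pm1$, with the $a_i$ as branch
values. The translations by $\frac12\Lambda$ give a Klein four-group of
isometries of $Y$, transitive on the cusps. A basis of $\Lambda$ gives an
ideal triangulation of $Y$ that is invariant under this group and is
combinatorially a tetrahedron. Opposite edges have equal $\lambda$-lengths.
Call these $\ell_1\le\ell_2\le\ell_3$. They determine $Y$ up to isometry
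\cite{Pe}.

Only finitely many geodesics between cusps have $\lambda$-length below a given
bound. So we may choose an invariant tetrahedral triangulation with minimal
$\ell_1+\ell_2+\ell_3$. By Ptolemy's relation, flipping the two edges of length
$\ell_3$ replaces $\ell_3$ by $(\ell_1^2+\ell_2^2)/\ell_3$. Hence
$\ell_3^2\le\ell_1^2+\ell_2^2$.

By (\ref{gap}), the three triangles at a cusp have widths
$$\alpha=\frac{\ell_1}{\ell_2\ell_3},\qquad \beta=\frac{\ell_2}{\ell_1\ell_3},
\qquad \ka=\frac{\ell_3}{\ell_1\ell_2}.$$
These add up to $1$ and are proportional to $\ell_1^2,\ell_2^2,\ell_3^2$, so
$\alpha\le\beta\le\ka\le1/2$. Let $u_3,u_1,u_2$ be consecutive neighbours of
$\infty$, with $\ell(u_j)=\ell_j$. After a translation and perhaps a
reflection they have the stated positions.

Let $u_2'$ be the third vertex of the triangle below the edge $u_3u_1$. It has
the colour of $u_2$, and $|\det(u_1,u_2')|=\ell_3$. Ptolemy's relation gives
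$\ell(u_2')=(\ell_1^2+\ell_3^2)/\ell_2$, and (\ref{gap}) gives $\xi(u_2')$.
In the same way $u_3'$ is found below the edge $u_1u_2$. \BOX\\

We have $1/3\le\ka\le1/2$, $\beta\ge(1-\ka)/2$ and
$(\frac12-\beta)(\frac12-\ka)\ge0$. Therefore
\begin{equation}\label{ineq}
\beta\ka\ge\tfrac19,\qquad \alpha\ka\ge\tfrac29-\beta\ka,\qquad
\alpha\ge\tfrac12-2\beta\ka .
\end{equation}

\begin{definition}
An element $M\in{\rm PSL}_2(\RR)$ is {\bf\em admissible} if the coset
$\Gamma M$ contains no elliptic element.
\end{definition}

This depends only on the double coset $\Gamma M\Gamma$, and it is preserved by
inversion. It means that either $M\in\Gamma$, or $\pi(M\tau)\ne\pi(\tau)$ for
all $\tau\in\HH$.

\begin{lemma}\label{four}
If $M$ is admissible and $u,u'$ are cusp vectors of the same colour, then
$|\det(Mu,u')|$ is either $0$ or at least $4$.
\end{lemma}

\noindent
{\bf Proof:} Choose $\gamma\in\Gamma$ with $\gamma u'=\pm u$. By
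(\ref{trace}), the traces of the elements $T_{u'}^kM\gamma$ form an arithmetic
progression of step $|\det(Mu,u')|$. This progression avoids the interval
$(-2,2)$. \BOX\\

We need Ratner's orbit closure theorem \cite{Ra} for the diagonal subgroup of
${\rm PSL}_2(\RR)^2$, which is a maximal connected subgroup. It says that for
any $M$, either $\Gamma M\Gamma$ is dense in ${\rm PSL}_2(\RR)$, or
$\Gamma_M=\Gamma\cap M^{-1}\Gamma M$ has finite index in $\Gamma$. The elliptic
elements form a nonempty open set. So the second case holds when $M$ is
admissible.

Let $M$ be admissible and put $C^\circ=\HH/\Gamma_M$. The maps $x=\pi(\tau)$
and $y=\pi(M\tau)$ are unramified coverings $C^\circ\ra Y$. They have the same
finite degree $d_C$, by comparison of areas. They extend to the
compactification $\bar C$ of $C^\circ$, which is the normalization of a curve
$C\subset\PP^1\times\PP^1$ of bidegree $(d_C,d_C)$.

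We call $C$ an {\em admissible curve}. The diagonal $\Delta$ arises from
$M\in\Gamma$. On every other admissible curve we have $x\ne y$ throughout
$C^\circ$. The points of $\bar C\setminus C^\circ$ are the {\em cusps} of $C$.
A cusp is {\em shared}, of colour $i$, if $x=y=a_i$ there. Its type is the pair
of multiplicities of $x$ and $y$.

\section{Structure of the admissible curves}

This section is devoted to the following classification.

\begin{prop}\label{str}
Up to a M\"obius transformation of $Y$, the admissible curves other than
$\Delta$ are as follows.
\begin{itemize}
\item[(i)] For the values $0,\infty,1,-1$: the curve {\rm (R)}, and the two
copies $y=1/x$ and $y=-x$ of {\rm (N)}.
\item[(ii)] For the values $0,\infty,1,-1/8$: the curve {\rm (G)} and its
transpose.
\item[(iii)] For $\infty$ and the cube roots of unity: the curve {\rm (S)}.
\end{itemize}
For all other quadruples there are none.
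\end{prop}

We first check the examples.

\begin{lemma}\label{ex}
The four examples are normalizations of admissible curves, with the
following data.
$$
\begin{array}{c|c|c|l|l}
 &d_C&\text{genus}&\text{types of the shared cusps}&\text{other cusps}\\ \hline
{\rm N}&1&0&(1,1)\text{ over }\pm1&(0,\infty),\ (\infty,0)\\
{\rm G}&2&0&(1,2)\text{ over }0,1;\ (2,1)\text{ over }\infty,-\frac18
 &(1,-\frac18),\ (0,\infty)\\
{\rm R}&4&1&(1,3),(3,1)\text{ over each value}&\text{none}\\
{\rm S}&6&1&(1,1),(1,4),(4,1)\text{ over each value}&\text{none}
\end{array}
$$
Each has $2d_C$ shared cusps, and $\bar C\ra\PP^1\times\PP^1$ is an immersion.
\end{lemma}

\noindent
{\bf Proof:} The case (N) is clear. For (G) use
$$x-1=\frac{-t(t-3)}{(t-1)^2},\qquad y-1=\frac{(t-3)^2}{8(t-1)},$$
$$x+\tfrac18=\frac{(t+3)^2}{8(t-1)^2},\qquad y+\tfrac18=\frac{t(t+3)}{8(t-1)}.$$
For (R), the zeros and poles are visible from the formulas. We have $x=y$ at
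$u=\pm2$, and
$$x^2-1=\frac{(u+2)^3(u-2)}{16(u+1)},\qquad
y^2-1=\frac{(u-2)^3(u+2)}{16(u+1)^3}.$$
For (S) we have $x-1=-(u+2)^2(u-1)/3u^2$, and likewise for $y$. So the points
over $1$ are $(u,v)=(1,1),(1,-2),(-2,1)$, of types $(1,1),(1,4),(4,1)$.
Multiplying $u$ and $v$ by a cube root of unity gives the other finite values.
The three points at infinity of the cubic lie over $\infty$ and have the same
three types.

In each case the listed points exhaust the ramification allowed by the
Riemann--Hurwitz formula. So $x$ and $y$ are unramified over $Y$, and the
curve is the image of the graph of an automorphism $M$ of $\HH$. The $2d_C$
shared cusps exhaust the intersections with $\Delta$, so $M$ is admissible.
At every point one of $x,y$ is unramified, so the map is an immersion. It is
birational onto its image because a shared cusp is determined by its colour
and type. \BOX

\begin{lemma}\label{arith}
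Let $M\notin\Gamma$ be admissible. Suppose that $M\tau=\lambda\tau+s$ with
$\lambda\ge1$, in a coordinate as in lemma~\ref{tri}. Then $\lambda$ is an
integer $p\le4$.
\begin{itemize}
\item[(a)] If $p=1$, then $s\notin\ZZ$ and $\beta\ka\le1/8$.
\item[(b)] If $p=2$, $3$ or $4$, then $s\in\ZZ$ and $(\alpha,\beta,\ka)$ equals
respectively
$$(\tfrac16,\tfrac13,\tfrac12),\qquad(\tfrac14,\tfrac14,\tfrac12),\qquad
(\tfrac13,\tfrac13,\tfrac13).$$
\end{itemize}
\end{lemma}

\noindent
{\bf Proof:} Let $u,u'$ be cusp vectors of the same colour, other than $(1,0)$.
Apply lemma~\ref{four} to their translates. For all $m,n\in\ZZ$ we get
\begin{equation}\label{test}
\ell(u)\ell(u')\,\big|\lambda(\xi(u)+m)+s-\xi(u')-n\big|
\in\{0\}\cup[4\sqrt\lambda,\infty).
\end{equation}

Take $u=u'=u_1$. Then the nonzero elements of $s+\lambda\ZZ+\ZZ$ have modulus
at least $4\beta\ka\sqrt\lambda$. So $\lambda$ is rational, say $P/Q$ in
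lowest terms, and this set is $s+Q^{-1}\ZZ$. If it contains $0$, then
$\beta\ka\le1/(4\sqrt{PQ})$, and (\ref{ineq}) gives $PQ\le5$. If it does not,
then $\beta\ka\le1/(8\sqrt{PQ})$ and $PQ=1$.

Since $P\ge Q$, it follows that $\lambda=p$ is an integer with $p\le5$. If
$p=1$, then $s\notin\ZZ$ because $M\notin\Gamma$, and we obtain (a). If
$p\ge2$, then $s\in\ZZ$, so we may take $s=0$, and
\begin{equation}\label{bk}
\beta\ka\le\frac1{4\sqrt p}.
\end{equation}

Suppose $p\ge3$. By (\ref{ineq}) and (\ref{bk}),
$\ell(u_2)^2=1/\alpha\ka<13<8\sqrt p$. Every real number is within $1/2$ of an
integer, so (\ref{test}) with $u=u'=u_2$ forces $(p-1)\ka\in\ZZ$. There are
three cases.
\begin{itemize}
\item If $p=5$, then $\ka=1/2$ and $\beta\ge1/4$. This contradicts (\ref{bk}).
\item If $p=4$, then $\ka=1/3$, and hence $\alpha=\beta=1/3$.
\item If $p=3$, then $\ka=1/2$ and $1/4\le\beta<0.29$. Here $\xi(u_3')=\beta$
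and $\ell(u_3)\ell(u_3')=1/\alpha\beta<20$. By (\ref{test}) for the pair
$(u_3,u_3')$, the number $(4\beta-1)/\alpha\beta$ is $0$ or at least
$4\sqrt3$. It is less than $3.2$, so $\beta=1/4$.
\end{itemize}

Now suppose $p=2$. Applying (\ref{test}) to $(u_2,u_2)$ gives
$1/\alpha\ge4\sqrt2$. Together with (\ref{ineq}) and (\ref{bk}), this places
both $1/\alpha$ and $1/\beta\ka$ in the interval $[4\sqrt2,9]$. For the pair
$(u_2',u_2)$ we compute
$$2\xi(u_2')-\xi(u_2)+1=\frac{\alpha-\beta\ka}{1-\beta},\qquad
\ell(u_2')\ell(u_2)=\frac{1-\beta}{\alpha\beta\ka}.$$
The product is $1/\beta\ka-1/\alpha$, which has modulus less than $4\sqrt2$. So
it vanishes, and $\alpha=\beta\ka$. This means $\ka=(1-\beta)/(1+\beta)$, and
therefore $1/3\le\beta\le\sqrt2-1$.

The vanishing also says that $Mu_2'$ is $\mu$ times a translate of $u_2$,
where
$$\mu^2=\frac{(1-\beta)^2}{2\beta^2}\in[1,2].$$
So at the cusp $u_2'$, an element of $\Gamma M$ has the form
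$\tau\mapsto\mu^2\tau+s'$. By the first part of the proof, $\mu^2$ is $1$ or
$2$. If $\mu^2=1$, then $\beta=\ka=\sqrt2-1$, which contradicts (a). Hence
$\mu^2=2$, so $\beta=1/3$, $\ka=1/2$ and $\alpha=1/6$. \BOX\\

\noindent
{\bf Proof of proposition~\ref{str}:} Let $C\ne\Delta$ be admissible. It meets
$\Delta$ with total multiplicity $2d_C$, and only at shared cusps. At a shared
cusp, $C$ or its transpose is given by an $M$ as in lemma~\ref{arith}. So the
type is $(1,p)$ or $(p,1)$ with $p\le4$. The branch is transverse to $\Delta$;
for $p=1$ this holds because $s\notin\ZZ$. Hence $C$ has exactly $2d_C$ shared
cusps.

The Euler characteristic of $C^\circ$ is $-2d_C$. Adding the shared cusps to
$C^\circ$ therefore gives a surface of Euler characteristic zero, that is,
$\CC^*$ or an elliptic curve. Pulled back to its universal cover, $x$ and $y$
are meromorphic functions on $\CC$ sharing the $a_i$. If all types are
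$(1,1)$, theorem~\ref{known} shows that $C$ is the graph of an involution
fixing two of the $a_i$ and exchanging the other two. These are the copies of
(N) in (i).

Otherwise some shared cusp has $p\ge2$, and lemma~\ref{arith} determines
$(\alpha,\beta,\ka)$ from $p$. The same applies to the example (G), (R) or (S)
with this $p$. So $Y$ is isometric to the surface of that example. The three
quadruples of values are invariant under complex conjugation, so the isometry
can be taken holomorphic, and it is then a M\"obius transformation. The three
quadruples are inequivalent, as their cross ratios show.

Finally $s\in\ZZ$ in case (b). So there is at most one admissible curve with a
shared cusp of a given colour and of type $(1,p)$, and at most one with type
$(p,1)$. By lemma~\ref{ex}, the listed curves already provide one for every
colour and both types. \BOX\\

We record two consequences of the table in lemma~\ref{ex}. First, the cusps
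that are not shared, taken over all admissible curves of $Y$, have distinct
images, and these lie off $\Delta$. So no second branch of an admissible curve
passes through such an image. Second, if $C$ is (G), (R) or (S) and has genus
$g_C$, then
\begin{equation}\label{excess}
2\big((d_C-1)^2-g_C\big)+\sum_{\text{shared cusps}}\max(p,q)\;>\;2d_C^2 .
\end{equation}
Indeed, these inequalities read $10>8$, $40>32$ and $84>72$.

\section{Implication of four shared values}

Let $f\ne g$ be nonconstant meromorphic functions sharing $a_1,\dots,a_4$,
which we take to be finite. Put $F=(f,g)$. Let $S$ be the set of shared points,
and give a point of $S$ the colour $i$ if it lies over $a_i$. Let
$$Z=F^{-1}(\Delta)\supset S,\qquad \Om=\CC\setminus Z .$$
Then $f$ and $g$ map $\Om$ to $Y$ and are nowhere equal on $\Om$.

In particular $\Om$ is hyperbolic. Let $\rho\,|dz|$ be its Poincar\'e metric.
We write $\|df\|$ and $\|dg\|$ for the norms of the derivatives in the
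hyperbolic metrics of $\Om$ and $Y$. They are at most $1$ by the Schwarz lemma.

The functions are not both rational. Otherwise $\Om$ would have area
$2\pi(\#Z-1)<2\pi(\deg f+\deg g)$, whereas the Schwarz lemma bounds this area
below by $4\pi\deg f$ and by $4\pi\deg g$.

For $r>1$ let $G_r(z)=\int_1^r{\bf 1}_{\{|z|<t\}}\,dt/t$. For a discrete set or
divisor $E$ in $\CC$, and for a measurable set $E'\subset\Om$, put
$$N(E)=\sum_{z\in E}G_r(z),\qquad A(E')=\int_{E'}G_r\,\rho^2 .$$
The first sum is taken with multiplicities only when $E$ is a divisor. Let
$T_f,T_g$ be the characteristic functions and put $T=T_f$. Let $L(t)$ be the
$\rho$-length of the circle $|z|=t$. For $K\subset Y$ compact and $\eta>0$, put
$$E(K,\eta)=\{z\in\Om\ :\ F(z)\in K\times K,\ \ \|df\|>1-\eta,\ \
\|dg\|>1-\eta\}.$$
From now on $r\ra\infty$ outside a set of finite measure. We choose this set so
that the second main theorem and the lemma on the logarithmic derivative hold
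for $f$, $g$ and the $a_i$.

\begin{lemma}\label{nev}
We have $\log r=o(T)$ and the following estimates.
\begin{itemize}
\item[(i)] $T_g=T+o(T)$ and $N(S)=2T+o(T)$. The shared points with
$\min(p,q)>1$ have counting function $o(T)$.
\item[(ii)] $A(\Om)=4\pi T+o(T)$ and
$A(\Om\setminus E(K,\eta))\le2\area(Y\setminus K)\,T+o(T)$.
\item[(iii)] $\int_1^rL(t)\,dt/t=o(T)$.
\end{itemize}
\end{lemma}

\noindent
{\bf Proof:} As distributions on $\CC$, the Laplacian of $\log\rho$ is
$\rho^2-2\pi\sum_{z\in Z}\delta_z$. By Jensen's formula,
$$A(\Om)=2\pi N(Z)+\int_0^{2\pi}\log\rho(re^{i\theta})\,d\theta+O(1).$$
Let $a(t)$ be the $\rho$-area of $\{|z|<t\}$. By concavity, the integral is at
most $\pi\log(a'(r)/2\pi r)$. By Borel's growth lemma, $\log a(r)$ and
$\log a'(r)$ are at most $O(\log^+A(\Om)+\log r)$ outside a set of finite
measure. The First Main Theorem gives
\begin{equation}\label{diag}
N(Z)\le N(F^*\Delta)\le T_f+T_g+O(1).
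\end{equation}
Since one of $f,g$ is transcendental, we get $A(\Om)\le(2\pi+o(1))(T_f+T_g)$.

On the other hand, integrating the First Main Theorem over $K$ gives
$$\int_{f^{-1}(K)}G_r\,\|df\|^2\rho^2=\area(K)\,T_f+O(1),$$
and similarly for $g$. Here $\area(K)$ can be arbitrarily close to $4\pi$.
Hence $T_g=T+o(T)$, $\log r=o(T)$ and $A(\Om)=4\pi T+o(T)$. It also follows
that
$$\int_\Om G_r\,(2-\|df\|^2-\|dg\|^2)\rho^2=o(T),$$
and that $A(\Om\setminus f^{-1}(K))$ and $A(\Om\setminus g^{-1}(K))$ are at
most $\area(Y\setminus K)T+o(T)$. This proves (ii).

The second main theorem, truncated at level one, gives $N(S)\ge2T-o(T)$. The
order of $F^*\Delta$ at a shared point is at least $\min(p,q)$. So (i) follows
from (\ref{diag}).

Finally $L(t)^2\le2\pi t\,a'(t)$, and the Cauchy--Schwarz inequality gives
$$\Big(\int_1^rL(t)\frac{dt}t\Big)^2\le2\pi A(\Om)\log\frac{a(r)}{a(1)}
=o(T^2).\qquad\BOX$$

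\begin{lemma}\label{osc}
Let $U_\nu\subset\CC$ be disjoint simply connected domains, and let
$K_\nu\subset U_\nu$ be compact and connected. Suppose that every arc from
$K_\nu$ to the complement of $U_\nu$ has $\rho$-length at least $b>0$, with $b$
independent of $\nu$. Then
$$\sum_\nu\Big(\max_{K_\nu}G_r-\min_{K_\nu}G_r\Big)=o(T).$$
\end{lemma}

\noindent
{\bf Proof:} A circle $|z|=t$ that meets $K_\nu$ must leave $U_\nu$, unless
$0\in U_\nu$. So it meets at most $1+L(t)/b$ of the sets $K_\nu$. Integrate
against $dt/t$ and use lemma~\ref{nev}. \BOX

\begin{lemma}\label{lim}
Let $z_n\in E(K,\eta_n)$ with $\eta_n\ra0$, and let $\Pi_n:\HH\ra\Om$ be
universal coverings with $\Pi_n(i)=z_n$. Then a subsequence of $F\circ\Pi_n$
converges locally uniformly to a map $(\pi\circ M_1,\pi\circ M_2)$, where
$M_1,M_2\in{\rm PSL}_2(\RR)$ and $M_2M_1^{-1}$ is admissible.
\end{lemma}

\noindent
{\bf Proof:} Lift $f\circ\Pi_n$ and $g\circ\Pi_n$ to self-maps $f_n,g_n$ of
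$\HH$ that send $i$ into a fixed compact set. Along a subsequence they
converge. The limits $M_1,M_2$ are automorphisms, by the equality case of the
Schwarz lemma. For $\gamma\in\Gamma$ the function $\gamma g_n-f_n$ has no zero,
since $f\ne g$ on $\Om$. By Hurwitz's theorem, $\gamma M_2M_1^{-1}$ either has
no fixed point in $\HH$ or is the identity. \BOX\\

In what follows, $C$ runs through the admissible curves of $Y$, including
$\Delta$. By proposition~\ref{str} there are finitely many.

\begin{lemma}\label{cur}
There are a sequence $r\ra\infty$ and numbers $w_C\ge0$, with
$\sum w_Cd_C=1$ and $w_\Delta=0$, such that along this sequence
$$\frac1T\int_\CC G_r\,F^*\theta\ \longrightarrow\ \sum_Cw_C\int_C\theta$$
for every smooth $(1,1)$-form $\theta$ on $\PP^1\times\PP^1$.
\end{lemma}

\noindent
{\bf Proof:} Consider the rational functions
$$W_1=\frac{(x-a_1)(y-a_2)}{(x-a_2)(y-a_1)},\qquad
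W_2=\frac{(x-a_3)(y-a_4)}{(x-a_4)(y-a_3)},$$
and the curve $\Theta=(f,g,W_1\circ F,W_2\circ F)$ in $(\PP^1)^4$. We have
\begin{equation}\label{W}
W_1-1=\frac{(a_1-a_2)(x-y)}{(x-a_2)(y-a_1)},
\end{equation}
and similarly for $W_2$. So each coordinate of $\Theta$ omits three values on
$\Om$. By the Schwarz lemma, $\Theta$ is Lipschitz from $(\Om,\rho)$ to
$(\PP^1)^4$ with its Fubini--Study metric.

The positive currents $\theta\mapsto T^{-1}\int G_r\Theta^*\theta$ thus have
bounded mass, and they converge along a sequence. The limit is closed, by
Stokes' theorem and lemma~\ref{nev}(iii).

Let $\hat C\subset(\PP^1)^4$ be the lift of $C$ by $(W_1,W_2)$, and let
$\theta$ be supported away from all the $\hat C$. Given $K$, lemma~\ref{lim}
shows that $\Theta^*\theta$ vanishes on $E(K,\eta)$ for small $\eta$. By
lemma~\ref{nev}(ii), the value of the limit on $\theta$ is
$O(\area(Y\setminus K))$, and hence zero. By the support theorem for closed
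positive currents, the limit is $\sum w_C[\hat C]$ with $w_C\ge0$. Testing on
the Fubini--Study forms of the factors gives $\sum w_Cd_C=1$ and
$$T_{W_j\circ F}=\sum_Cw_C\deg(W_j|_{\bar C})\,T+o(T).$$

It remains to see that $w_\Delta=0$. Both $W_j$ are constant on $\Delta$. For
$C\ne\Delta$, formula (\ref{W}) shows that $W_1-1$ vanishes on $\bar C$ exactly
at the shared cusps of colours $3$ and $4$, and to first order. The same holds
for $W_2-1$ with the colours $1$ and $2$. So the two degrees add up to $2d_C$.

Likewise, at each point of $S$ one of the $W_j\circ F$ equals $1$, and neither
is identically $1$. The First Main Theorem gives
$$2T+o(T)=N(S)\le T_{W_1\circ F}+T_{W_2\circ F}+O(1)=2(1-w_\Delta)T+o(T).
\qquad\BOX$$

From now on $r$ runs through this sequence. Our next task is to assign most
shared points to cusps of the admissible curves.

For $z\in S$ let $\Pi_z:\DD\ra\Om\cup\{z\}$ be the {\em cusp covering}. This
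means that $\Pi_z(0)=z$, and that $\DD^*\ra\Om$ is the covering associated with
a small loop around $z$. It is unique up to rotation. Put
$$D_0=\{|\zeta|<e^{-2\pi}\},\qquad D_1=\{|\zeta|\le e^{-4\pi}\}.$$
By Shimizu's lemma, the maps $\Pi_z$ are injective on $D_0$ and the discs
$\Pi_z(D_0)$ are disjoint. So lemma~\ref{osc} applies to the sets
$\Pi_z(D_1)\subset\Pi_z(D_0)$, with $b=\log2$.

Define in the same way $\pi_i:\DD\ra Y\cup\{a_i\}$, and
$\iota_c:\DD\ra C^\circ\cup\{c\}$ for each shared cusp $c$ of a curve $C$. If
$z$ has colour $i$ and type $(p,q)$, then
$$F\circ\Pi_z=(\pi_i\circ f_z,\ \pi_i\circ g_z).$$
Here $f_z,g_z$ are self-maps of $\DD$ that vanish only at $0$, to orders $p$
and $q$. If $c$ has colour $i$ and type $(p,q)$, then after a rotation
$$(x,y)\circ\iota_c=(\pi_i(\zeta^p),\ \pi_i(\theta_c\zeta^q)),\qquad
|\theta_c|=1.$$

Let $S_c(\ep)$ be the set of $z\in S$ that have the colour and type of $c$ and
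satisfy, after a rotation,
$$|f_z(\zeta)-\zeta^p|<\ep,\qquad|g_z(\zeta)-\theta_c\zeta^q|<\ep\qquad
\text{for }|\zeta|\le1-\ep .$$
For small $\ep$, the sets $S_c(\ep)$ of different cusps are disjoint.

\begin{lemma}\label{equi}
If $c$ is a shared cusp of $C$ and $\ep>0$ is small, then
$N(S_c(\ep))=w_CT+o(T)$.
\end{lemma}

\noindent
{\bf Proof:} We first show that
\begin{equation}\label{most}
N\Big(S\setminus\bigcup_cS_c(\ep)\Big)=o(T).
\end{equation}
By lemma~\ref{nev}(i) we need only consider points with $\min(p,q)=1$. Let
$R=\{e^{-8\pi}\le|\zeta|\le e^{-4\pi}\}$, an annulus of hyperbolic area $1/4$.
Fix $K$. We claim that for small $\eta$, such a point $z$ lies in some
$S_c(\ep)$ whenever $\Pi_z(R)$ meets $E(K,\eta)$.

Take a sequence of such points $z$, of one colour, with $\eta\ra0$. At some
point of $R$, both $|f_z|$ and $|g_z|$ exceed a positive constant depending
only on $K$. Since $|f_z|\le|\zeta|^p$ and $|g_z|\le|\zeta|^q$, the types are
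bounded. Pass to a subsequence with constant type along which $f_z$ and $g_z$
converge.

The limits vanish only at $0$, to orders $p$ and $q$. Each is an infinitesimal
isometry of $\DD^*$ at one point, and hence a covering of $\DD^*$. So they are
unimodular multiples of $\zeta^p$ and $\zeta^q$. By lemma~\ref{lim}, the limit
disc lies on an admissible curve. It is the covering associated with a power
of the loop around a shared cusp $c$. This power is one, because
$\min(p,q)=1$. The claim follows.

For the remaining points $z$, the disjoint annuli $\Pi_z(R)$ lie outside
$E(K,\eta)$. By lemmas~\ref{osc} and \ref{nev}(ii), their counting function is
at most $8\area(Y\setminus K)T+o(T)$. As $K$ is arbitrary, (\ref{most})
follows. It implies that decreasing $\ep$ changes $N(S_c(\ep))$ only by $o(T)$.

Next choose a smooth function $\varphi\ge0$ with compact support in
$Y\times Y$. We require that this support meet the admissible curves only in
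the image of $\iota_c(D_1)$, and that $\theta=\varphi\cdot x^*\omega_Y$ satisfy
$I=\int_C\theta>0$. Given $\ep'>0$, for $\ep$ small enough we have
$$\int_{\Pi_z(D_1)}F^*\theta\ge(1-\ep')I\qquad\text{for all }z\in S_c(\ep).$$
Lemmas~\ref{osc} and \ref{cur} give $(1-\ep')N(S_c(\ep))\le w_CT+o(T)$. Hence
$N(S_c(\ep))\le w_CT+o(T)$.

Now add these inequalities over all $c$. We have $w_\Delta=0$, and every other
$C$ has $2d_C$ shared cusps. So the right sides add up to $2T+o(T)$. The left
sides do too, by (\ref{most}) and lemma~\ref{nev}(i). Each inequality is
therefore an equality. \BOX\\

Theorem~\ref{main} now reduces to the following proposition. Its proof is a
counting argument, similar to that of \cite{LW}, applied to an admissible curve.

\begin{prop}\label{last}
The image of $F$ lies in an admissible curve.
\end{prop}

\noindent
{\bf Proof:} Suppose that it does not. Let $C_*$ be an admissible curve of the
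kind (G), (R) or (S), with equation $\sigma$ and bidegree $(d_*,d_*)$. The main
step is to show that $w_{C_*}=0$.

For each $C\ne\Delta$ define a finite set $\Sigma_C\subset\bar C$. It is the
preimage of $C_*$ if $C\ne C_*$, and the preimage of the singular locus of
$C_*$ if $C=C_*$. By the remarks after the proof of proposition~\ref{str},
every cusp in $\Sigma_C$ is shared.

For each shared cusp $c$ of $C$ choose Jordan domains
$c\in V_c\Subset V_c'\subset\bar C$. We require that the closures of the
$V_c'$ be disjoint and contain no further cusp, and that the $V_c$ cover
$\Sigma_C$. The branch of $\iota_c^{-1}$ with $c\mapsto0$ is defined on a
neighbourhood of $\overline{V_c'}$ and maps it to a relatively compact subset
of $\DD$.

Let $z\in S_c(\ep)$. Write $f_z=\chi_z^p$, where $\chi_z$ tends to the identity
locally uniformly as $\ep\ra0$. For small $\ep$, the map
$$j_z=\Pi_z\circ\chi_z^{-1}\circ\iota_c^{-1}$$
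is defined on a fixed neighbourhood of $\overline{V_c'}$. It satisfies
$j_z(c)=z$ and $f\circ j_z=x$. Moreover $g\circ j_z$ is uniformly close to $y$.

We check that for small $\ep$ the maps $j_z$ are injective on $V_c'$ and have
disjoint images. Suppose $j_z(P)=j_{z'}(P')$. Then $x(P)=x(P')$. If this value
lies in a small fixed neighbourhood of the $a_i$, then the common point lies in
$\Pi_z(D_0)\cap\Pi_{z'}(D_0)$, and so $z=z'$ and $P=P'$.

Otherwise, $j_z$ and $j_{z'}$ define the same inverse branch of $f$ on a disc
of fixed radius around $x(P)$. So the branches of $y\circ x^{-1}$ at $P$ and at
$P'$ are uniformly close on that disc. By compactness, distinct branches of the
admissible curves differ on such a disc by a fixed amount. Hence $P=P'$ for
small $\ep$. Then $j_z=j_{z'}$ by analytic continuation, and $z=z'$.

Since $f$ does not increase hyperbolic lengths, lemma~\ref{osc} applies to the
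sets $j_z(\overline{V_c})\subset j_z(V_c')$. We now count the zeros of
$\sigma\circ F\circ j_z$ in $V_c$, for $\ep$ small. They are isolated, because
$F(\CC)\not\subset C_*$.

If $C\ne C_*$, then by Rouch\'e's theorem their number is the number $m_c$ of
zeros of $\sigma|_{\bar C}$ in $V_c$. By B\'ezout's theorem,
$$\sum_cm_c=2d_Cd_* .$$

Now let $C=C_*$, and let $P$ be a point of $\Sigma_C$ or a shared cusp. Near
the image of $P$ write $\sigma=\sigma_P\sigma_P'$, where $\sigma_P$ defines the
smooth branch through $P$. By Rouch\'e's theorem, $\sigma_P'\circ F\circ j_z$
has ${\rm ord}_P(\sigma_P'|_{\bar C})$ zeros near $P$. All branches of $C_*$
are smooth, so by the genus formula these orders add up to
$2((d_*-1)^2-g_{C_*})$.

The other factor contributes a multiple zero at the shared cusp. If $c$ has
type $(p,1)$, its branch is a graph $x-a_i=O((y-a_i)^p)$. At $z$, the functions
$f-a_i$ and $g-a_i$ vanish to orders $p$ and $1$. So $\sigma_c\circ F$ vanishes
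there to order at least $p$. The type $(1,p)$ is symmetric. Altogether there
are at least $m_c$ zeros in $V_c$, where $\sum_cm_c$ is the left side of
(\ref{excess}). Thus
$$\sum_cm_c\ge2d_*^2+1 .$$

Lemmas~\ref{osc} and \ref{equi} now give
$$N(F^*C_*)\ \ge\ \Big(\sum_C2d_Cd_*w_C+w_{C_*}\Big)T-o(T)
=(2d_*+w_{C_*})T-o(T).$$
The First Main Theorem gives $N(F^*C_*)\le d_*(T_f+T_g)+O(1)=2d_*T+o(T)$. Hence
$w_{C_*}=0$.

So only the copies of (N) can have positive weight. By lemma~\ref{equi} and
(\ref{most}), the shared points of type other than $(1,1)$ have counting
function $o(T)$. Renumbering the values and passing to a subsequence, we may
assume that the points of colour $3$ have counting function at least
$T/2-o(T)$. With $B(x)=\prod_i(x-a_i)$, put
$$\psi=\frac{f'g'(f-g)^2}{B(f)B(g)},\qquad
\Phi=\frac{f'}{(f-a_1)(f-a_2)}-\frac{g'}{(g-a_1)(g-a_2)} .$$

Both are polynomials in the logarithmic derivatives of the $f-a_i$ and
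$g-a_i$. Hence their proximity functions are $o(T)$ and their poles lie in $S$.
The factor $(f-g)^2$ makes $\psi$ entire. The poles of $\Phi$ are simple, and
they are exactly the points of colour $1$ or $2$ with $p\ne q$. So $\psi$ and
$\Phi$ have characteristic $o(T)$.

At a point of colour $3$ and type $(1,1)$ we have
$$\psi=\frac{(f'-g')^2}{B'(a_3)^2},\qquad
\Phi=\frac{f'-g'}{(a_3-a_1)(a_3-a_2)}.$$
So $\Phi^2-(a_3-a_4)^2\psi$ vanishes at all these points. By the First Main
Theorem it vanishes identically. Then $\Phi$ is entire, which means that $a_1$
and $a_2$ are shared with multiplicities. By theorem~\ref{known}, the image of
$F$ lies in a copy of (N). This contradicts our assumption. \BOX\\

\noindent
{\bf Proof of theorem~\ref{main}:} By lemma~\ref{ex}, the pairs
$(x\circ h,y\circ h)$ share four values. Conversely, let $f\ne g$ share four
values. By proposition~\ref{last}, $F$ maps into an admissible curve
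$C\ne\Delta$. By proposition~\ref{str}, this curve is one of the four examples,
up to a M\"obius transformation and transposition. Lift $F$ to a map
$h:\CC\ra\bar C$. Since the values are shared, $h$ omits the cusps that are not
shared, and so it maps into $X$. \BOX\\

\noindent
{\bf Proof of corollary~\ref{cm}:} We may assume $f\ne g$ and apply
theorem~\ref{main}. By Picard's theorem, a nonconstant holomorphic map from
$\CC$ to $\CC^*$ or to an elliptic curve is surjective. In (G), (R) and (S),
each of the four values has a point of $X$ with $p\ne q$, and this inequality
persists at the preimages under $h$. So in these three cases no value is shared
with multiplicities. We are therefore in case (N), where all four are. \BOX

\end{document}
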